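# Scale-invariant MERA for diagonal rational conformal field theories, with nearly optimal bond dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vacuum of a diagonal unitary rational conformal field theory is approximated by a scale-invariant multi-scale entanglement renormalization ansatz (MERA) of finite bond dimension. The approximation holds in norm on local algebras. Accuracy $\varepsilon$ requires bond dimension $\exp\big((\log 1/\varepsilon)^{1/2+o(1)}\big)$, and we prove both the upper and the lower bound. Earlier rigorous constructions were restricted to free fields.

## 1. Introduction

A *MERA* on a Hilbert space $\hat V$ of dimension $\chi$ consists of an isometry $\hat w:\hat V\to\hat V^{\otimes3}$ and a unitary $\hat u$ on $\hat V^{\otimes 2}$. One *layer* maps each site $j\in\mathbb Z$ to the sites $3j-1,3j,3j+1$ by $\hat w$, and then applies $\hat u$ to each pair $(3j+1,3j+2)$. A state of the infinite chain is *scale-invariant* if the layer fixes it. Such states exist by the Markov–Kakutani theorem.

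Numerically, these states reproduce conformal field theories (CFTs) very well [2, 3]. Whether they can approximate an interacting CFT to arbitrary accuracy has remained open. Witteveen, Scholz, Swingle and Walter single out the extension of their circuits to interacting models as a challenging open problem [6, Outlook].

### Previous results

- Analytic and rigorous MERA constructions exist for free fermions and free bosons [1, 4–7]. All use second-quantized wavelets. For the Dirac CFT, [6] bounds the error in terms of a filter parameter whose numerically observed decay corresponds to $\chi=\mathrm{poly}(1/\varepsilon)$.
- König and Scholz [8] approximate correlation functions of interacting CFTs by matrix products of bond dimension $\mathrm{poly}(1/\varepsilon)$. These networks are not renormalization circuits.
- Cheng, Chen, Gu and Hung [9] construct fixed-point tensors of infinite bond dimension for Euclidean path integrals of rational CFTs.
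- Jones, Sopenko and Thorngren [10, Theorem E] prove that the time-zero observables of a diagonal rational CFT form a chain of infinite-dimensional sites.

### New results

Let $\mathcal A$ be a diffeomorphism covariant, completely rational conformal net [11], with vacuum $\Omega\in\mathcal H$ and conformal Hamiltonian $L_0$. Let $d(n)$ be the dimension of the spectral subspace $L_0\le n$. We assume Cardy growth:

$$d(n)\le e^{C\sqrt n}.\tag{C}$$

By modular invariance [18], (C) holds whenever $\mathcal A$ comes from a strongly rational vertex operator algebra. Our assumptions therefore cover all diagonal unitary minimal models and the $SU(N)_k$ WZW models [21]. By the recent preprint [19], which our proofs do not use, they cover every simple unitary strongly rational vertex operator algebra.

Let $\mathcal B(I)$, for bounded intervals $I\subset\mathbb R$, be the time-zero algebras of the full diagonal CFT of $\mathcal A$, and let $\omega$ be its vacuum (see Section 2). Put $r=1/20$. A *cell decomposition* is a type I factor $M_0\cong B(\mathcal K)$ whose integer translates $M_j$ commute and satisfy

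$$\mathcal B(i-\tfrac12+r,\;j+\tfrac12-r)\subset M_i\vee\dots\vee M_j\subset\mathcal B(i-\tfrac12-r,\;j+\tfrac12+r)\qquad(i\le j).$$

For finite $X\subset\mathbb Z$, write $M_X=\bigvee_{j\in X}M_j=B(\mathcal K^{\otimes X})$. Every bounded local observable lies in some $M_X$. If $\hat V\subset\mathcal K$, a state of the chain with sites $\hat V$ is thus a state of the CFT.

**Theorem 1.** For every $\nu>1/2$ there is $C$ with the following property. For every $\varepsilon\in(0,\frac12)$ there are a cell decomposition, a subspace $\hat V\subset\mathcal K$ of dimension

$$\chi\le\exp\big(C\log^\nu(1/\varepsilon)\big),$$

and a MERA on $\hat V$, such that every scale-invariant state $\hat\omega$ of this MERA satisfies

$$\|(\hat\omega-\omega)|_{M_X}\|\le\varepsilon\,|X|\log(2+\operatorname{diam}X)\qquad\text{for all finite }X\subset\mathbb Z .$$

**Theorem 2.** If $\mathcal A$ is nontrivial, there are $c,\varepsilon_0>0$ with the following property. Take any cell decomposition and any $\varepsilon\le\varepsilon_0$. If a state supported on a $\chi$-dimensional subspace of $\mathcal K$ is within $\varepsilon$ of $\omega|_{M_0}$, then

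$$\chi\ge\exp\big(c\log^{1/2}(1/\varepsilon)\big).$$

So the error decays faster than any power of $\chi$, and the exponent $1/2$ is optimal. The cells depend on $\varepsilon$, as the wavelets do in [6]. Theorem 1 is an existence statement about the continuum theory. It gives no algorithm for the tensors and does not concern a prescribed lattice Hamiltonian.

### Method

We start from the idea of Stottmeister, Morinelli, Morsella and Tanimoto [1]. They identify lattice observables with continuum observables at a fixed resolution, and read the scaling equation between two resolutions as a MERA layer. Their scaling function acts on a one-particle space, which an interacting theory lacks. We replace it by a type I factor, and the scaling equation becomes (6) below.

Two difficulties remain. The factor must be chosen so that the vacuum has nearly finite rank on it (Sections 4 and 5). The truncation errors must also not accumulate over infinitely many layers (Section 6).

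We may assume $\nu<1$, and we fix $\beta$ with $1<\beta<2\nu$. Constants $C,c>0$ depend only on $\mathcal A$, $\nu$ and choices made once. Distances between states are norm distances.

## 2. The full theory and its cuts

We use the standard properties of $\mathcal A$: Haag duality, the Reeh–Schlieder property, the split property and strong additivity. The local algebras are type III factors, and $\mathcal H$ is separable. We write $U$ for the projective representation of diffeomorphisms and $\mu<\infty$ for the two-interval index.

Let $S^1=\mathbb R/2\pi\mathbb Z$. Fix an increasing diffeomorphism $x\mapsto x^+$ from $\mathbb R$ onto $(0,\pi)$, and put $x^-=-x^+$. For $I=(a,b)$ define

$$\mathcal L(x)=\mathcal A((x^-,x^+)),\qquad\mathcal R(x)=\mathcal L(x)',$$

$$\mathcal B(I)=\mathcal R(a)\cap\mathcal L(b)\ \supset\ \mathcal C(I)=\mathcal A(I^+)\vee\mathcal A(I^-).$$

This is an irreducible inclusion of type III factors of index $\mu$ [11]. Its unique normal conditional expectation $\mathsf E_I$ satisfies the Pimsner–Popa bound [17]

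$$x\le\mu\,\mathsf E_I(x)\qquad(x\ge0).\tag{1}$$

For $I\subset J$, the elements of $\mathsf E_J(\mathcal B(I))$ commute with $\mathcal C(J\setminus\bar I)$, so they lie in $\mathcal C(I)$ by strong additivity. Hence $\mathsf E_J$ extends $\mathsf E_I$, and we write $\mathsf E$ for all of them.

Let $\mathcal A_{\mathbb R}$ be $\mathcal A$ in the Cayley coordinate. Diffeomorphism covariance and the split property give compatible isomorphisms

$$\mathcal C(I)\cong\mathcal A_{\mathbb R}(I)\,\bar\otimes\,\mathcal A_{\mathbb R}(-I),$$

induced by $x^\pm\leftrightarrow\pm x$. Let $\omega$ be the vector state of $\Omega\otimes\Omega$, composed with $\mathsf E$. By Longo and Rehren [12], $(\mathcal B,\omega)$ is the time-zero net of the diagonal CFT on $\bigoplus_\rho\mathcal H_\rho\otimes\mathcal H_{\bar\rho}$ with its vacuum. Let $\Xi$ be the GNS vector of $\omega$.

Let $g$ be an increasing affine map. Choose an odd, orientation-preserving circle diffeomorphism $\gamma$ with $\gamma(x^+)=g(x)^+$ near $\bar I$, and put $\alpha_g=\operatorname{Ad}U(\gamma)$ on $\mathcal B(I)$. Two choices of $U(\gamma)$ differ by a product of unitaries in $\mathcal L(a)$ and $\mathcal R(b)$. So $\alpha_g:\mathcal B(I)\to\mathcal B(gI)$ is well defined. It commutes with $\mathsf E$ by uniqueness, and hence preserves $\omega$. We write $\tau_x$ for translation by $x$ and $\delta$ for dilation by $3$.

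A *cut* in $(a,b)$ is a type I factor $F$ with $\mathcal L(a)\subset F\subset\mathcal L(b)$. Cuts exist by the split property. The cut $gF=U(\gamma)FU(\gamma)^*$ is again independent of $\gamma$. If $F_1,F_2$ are cuts in $(a_1,b_1),(a_2,b_2)$ with $b_1<a_2$, then $F_2\cap F_1'$ is a type I factor between $\mathcal B(b_1,a_2)$ and $\mathcal B(a_1,b_2)$. Such relative commutants are also used in [10].

**Lemma 3.** Let $F$ be a cut in $I=(a,b)$.

1. There are isomorphisms $\pi_-:B(\mathcal H)\to F$ and $\pi_+:B(\mathcal H)\to F'$ that are the identity on $\mathcal L(a)$ and on $\mathcal R(b)$ respectively.
2. Any other cut in $I$ is conjugate to $F$ by a unitary in $\mathcal B(I)$.

*Proof.* Write $F=B(\mathcal K_1)$. All nonzero separable normal representations of the type III factor $\mathcal L(a)$ are unitarily equivalent. Comparing $\mathcal K_1$ with $\mathcal H$ gives $\pi_-$, and $\pi_+$ is obtained in the same way.

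Given a second cut with maps $\tilde\pi_\pm$, the rule $\pi_-(x)\pi_+(y)\mapsto\tilde\pi_-(x)\tilde\pi_+(y)$ defines an automorphism of $B(\mathcal H)$. It fixes $\mathcal L(a)$ and $\mathcal R(b)$ pointwise, so its implementing unitary lies in $\mathcal B(I)$. ∎

## 3. Dominated states look like the vacuum at short distances

In this section $I\subset J$ are concentric intervals with $|I|=\lambda|J|$ and $\lambda<1$. The first lemma refines the cluster argument of Fredenhagen and Jörß [15]. Its logarithmic dependence on $K$ is essential.

**Lemma 4.** If a state $\phi$ on $\mathcal C(J)$ satisfies $\phi\le K\omega$, then

$$\|(\phi-\omega)|_{\mathcal C(I)}\|\le11\,(2+\log K)\sqrt\lambda .$$

*Proof.* Center the intervals at $0$. Then $\mathcal C(I)$ and $\mathcal C(J)$ are local algebras of the chiral net $\mathcal A\otimes\mathcal A$. In this proof, $\Omega$ and $P\ge0$ denote its vacuum and translation generator.

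By Haag duality, $\phi=\langle a\Omega,\,\cdot\,\Omega\rangle$ for some $a$ localized in the complement of $J$, with $0\le a\le K$ and $\omega(a)=1$. A Möbius map takes this complement to $(-\frac12,\frac12)$ and takes $I$ to $z_0+(-\frac12,\frac12)$. Comparing cross ratios gives $z_0=(1+\lambda)/(2\sqrt\lambda)$. We work in this position.

Let $b$ be localized in $(-\frac12,\frac12)$, with $\|b\|\le1$ and $\omega(b)=0$. Put

$$f(z)=\langle a\Omega,e^{izP}b\Omega\rangle\quad(\operatorname{Im}z\ge0),\qquad f(z)=\langle b^*\Omega,e^{-izP}a\Omega\rangle\quad(\operatorname{Im}z\le0).$$

For real $|z|>1$, locality shows that both expressions equal $\omega(a^{1/2}\tau_z(b)a^{1/2})$, which has modulus at most $1$. Thus $f$ is holomorphic off $[-1,1]$, including at $\infty$, and $|f|\le K$. Uniqueness of the vacuum gives $f(\infty)=0$.

In either half-plane, the harmonic measure of $[-1,1]$ at a point with $|z|>1$ is at most $\frac2\pi\arcsin(1/|z|)\le1/|z|$. The two-constants theorem gives $|f(z)|\le K^{1/|z|}$. So $|f|\le e$ on the circle $|z|=2+\log K$.

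Schwarz's lemma at $\infty$ now gives $|f(z_0)|\le e(2+\log K)/z_0$. If $z_0$ lies inside that circle, the same bound follows from $|f(z_0)|\le1$. Subtracting the vacuum expectation at most doubles the norm of an observable, and $4e<11$. ∎

**Lemma 5.** For each $\theta>0$ there is $c_\theta>0$ with the following property. If a state $\phi$ on $\mathcal B(J)$ satisfies $\phi\le K\omega$, and $\lambda\le c_\theta(2+\log K)^{-2}$, then $\|(\phi-\omega)|_{\mathcal B(I)}\|\le\theta$.

*Proof.* By Lemma 4 and rescaling, it suffices to find $\theta',\lambda_0>0$ such that any state $\psi$ on $\mathcal B(-1,1)$ that is within $\theta'$ of $\omega$ on $\mathcal C(-1,1)$ is within $\theta$ of $\omega$ on $\mathcal B(-\lambda_0,\lambda_0)$.

Choose $\theta'$ with $4\sqrt{2\mu\theta'}\le\theta/2$. Take a type I factor $M$ between $\mathcal B(-\frac12,\frac12)$ and $\mathcal B(-1,1)$, and a finite-rank projection $e\in M$ with $\omega(1-e)\le\theta'$. By (1), $\psi(1-e)\le2\mu\theta'$. Hence

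$$|\psi(y)|\le\|eye\|+\theta/2\qquad(y\in M,\ \|y\|\le2).$$

Let $y_n\in\mathcal B(-1/n,1/n)$ satisfy $\|y_n\|\le2$ and $\omega(y_n)=0$. Every weak limit point commutes with $\mathcal L(0)\vee\mathcal R(0)=B(\mathcal H)$, so it is a scalar, and thus zero. Since $eMe$ is finite-dimensional, $\|ey_ne\|\to0$. This holds for every such sequence, so $\lambda_0$ exists. ∎

## 4. Local energies

We recall a construction of Morinelli, Tanimoto and Weiner [13, proof of Proposition 3.1]. Let $L_k$ be the Virasoro generators, $c_{\mathcal A}$ the central charge, and $N\ge4$. Put

$$H=\frac{L_0}N+\frac{c_{\mathcal A}}{24}\Big(N-\frac1N\Big),\qquad P_{\rm e},P_{\rm o}=\frac H2\pm\frac{L_N+L_{-N}}{4N}.$$

Parametrize $S^1$ linearly by $y\in\mathbb R/2N\mathbb Z$. The operators $P_{\rm e}$ and $P_{\rm o}$ have spectrum $[0,\infty)$. They generate the flows of $\pi^{-1}\cos^2(\pi y/2)\partial_y$ and $\pi^{-1}\sin^2(\pi y/2)\partial_y$. Each is the closure of a sum of $N$ commuting positive operators, affiliated with the algebras of the arcs $(k-1,k+1)$, with $k$ even and odd respectively.

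The $\mathfrak{sl}_2$ identity of Buchholz, D'Antoni and Longo [14, Theorem 3.3] reads, in this normalization,

$$e^{-2sH}=e^{-aP_{\rm o}}e^{-2bP_{\rm e}}e^{-aP_{\rm o}},\qquad a=2\tanh(s/2),\quad b=\sinh s,\quad s>0.\tag{2}$$

Let $f:[-1,1]\to S^1$ be a smooth orientation-preserving embedding. Transporting one of the summands above by a diffeomorphism gives a positive operator $A(f)$, affiliated with $\mathcal A(f(-1,1))$. It implements on that factor the flow of $f_*(\pi^{-1}\cos^2(\pi y/2)\partial_y)$, and the infimum of its spectrum is $0$. These properties determine it, since the algebra is a factor. In particular, $U(\gamma)A(f)U(\gamma)^*=A(\gamma\circ f)$.

For an orientation-preserving diffeomorphism $\Psi:\mathbb R/2N\mathbb Z\to S^1$, put $A_k=A(\Psi(k+\cdot))$ and

$$X_k=e^{-aA_k}\ \ (k\text{ odd}),\qquad Y_k=e^{-bA_k}\ \ (k\text{ even}),\qquad Z=\prod_{k\text{ even}}Y_k\prod_{k\text{ odd}}X_k .$$

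By (2), $Z^*Z$ is unitarily equivalent to $e^{-2sH}\le e^{-2sL_0/N}$. Therefore

$$Z\text{ is within }e^{-sn/N}\text{ in norm of an operator of rank at most }d(n).\tag{3}$$

**Lemma 6.** If $f$ is of Gevrey class $\beta$ near $[-1,1]$, then $\|1_{(E,\infty)}(A(f))\Omega\|\le C_f\exp(-c_fE^{1/\beta})$.

*Proof.* Using Gevrey bump functions, extend $f$ to a Gevrey diffeomorphism $\Psi$ with $N=4$. Then $A(f)$ commutes with and is dominated by

$$S=\sum_{k\text{ even}}A_k=\text{const}+\sum_{l\in\mathbb Z}v_lL_l .$$

The $v_l$ are the Fourier coefficients of a Gevrey vector field, so $|v_l|\le Ce^{-2c|l|^{1/\beta}}$.

The energy bound $\|L_l\xi\|\le C(1+|l|)^{3/2}\|(1+L_0)\xi\|$ of [16] gives

$$\|L_{l_1}\cdots L_{l_n}\Omega\|\le C^n\Big(1+\sum_i|l_i|\Big)^n\prod_i(1+|l_i|)^{3/2}\le(Cn^\beta)^n\prod_ie^{c|l_i|^{1/\beta}}.$$

Summing, $\|S^n\Omega\|\le(Cn^\beta)^n$. The tail is therefore at most $(Cn^\beta/E)^n$. Take $n$ to be a small multiple of $E^{1/\beta}$. ∎

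## 5. A cut with small entanglement

Let $M$ be a type I factor in some $\mathcal B(I)$. The *$M$-rank* of a vector in the GNS space of $\omega$ is the rank of its density matrix on $M$, that is, its Schmidt rank. It is subadditive. It does not increase under operators that lie in $M$ or commute with $M$.

We first construct a local test that, when it succeeds, leaves little entanglement across a cut. We then repeat the test until it succeeds.

### The test

Fix a cut $F$ in $(-1,1)$, with maps $\pi_\pm$ as in Lemma 3. Fix odd, orientation-preserving embeddings $\kappa_0,\kappa_\pi:[-3,3]\to S^1$ such that

- $\kappa_0(0)=0$, and $\kappa_0(y)=y^+$ on $[1,3]$;
- $\kappa_\pi(0)=\pi$, and $\kappa_\pi(y)=y^+$ on $[-3,-1]$.

For each of them, form the product $Y_{-2}Y_0Y_2X_{-1}X_1$ from the energies $A(\kappa(k+\cdot))$. This gives contractions $\Gamma_0\in\mathcal L(3)$ and $\Gamma_\pi\in\mathcal R(-3)$. Put

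$$T_+=\pi_+(\Gamma_0)\in F',\qquad T_-=\pi_-(\Gamma_\pi)\in F,\qquad T=T_-T_+ .$$

The operator $T_+$ commutes with $\pi_+(\mathcal R(3))=\mathcal R(3)$ and with $\mathcal L(-1)\subset F$. Thus $T_+\in\mathcal B(-3,3)$, and likewise $T_-\in\mathcal B(-3,3)$. As $s\to0$, $T\to1$ strongly. We fix $s$ so that

$$\omega(1-T^*T)\le\frac1{8\mu}.\tag{4}$$

Call an affine map $g$ *admissible* if $g(0)\in2\mathbb Z$ and its slope $g'$ is $1$ or $3$.

**Lemma 7.** Let $g,h$ be admissible, with $\Delta=h(0)-g(0)\ge100$. Let $M=hF\cap(gF)'$ and $0<\eta<\frac12$. Then $\alpha_g(T)\alpha_h(T)\Xi$ is within $\eta$ of a vector of $M$-rank at most $d(n)$, where

$$n=C(\log\Delta)^2\log^\beta(\Delta/\eta).$$

*Proof.* **Step 1: a logarithmic coordinate.** We write $\Delta=\ell_0+\dots+\ell_{N-1}$ with $N\le C\log\Delta$, where

- each $\ell_k$ is a power of $3$, and consecutive ratios lie in $\{\frac13,1,3\}$;
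- the first four terms equal $g'$ and the last four equal $h'$.

To do so, set aside these eight terms and take the longest sequence $1,3,\dots,3^q,\dots,3,1$ whose sum fits in what is left. The remainder is less than $4\cdot3^q$. Absorb it by inserting at most three repeats of each power. Since all terms are odd and $\Delta$ is even, $N$ is even.

Let $\psi_0$ be the piecewise linear function with $\psi_0(0)=g(0)$ and slope $\ell_k$ on $[k,k+1]$. Let $\psi$ be its convolution with a fixed even, nonnegative mollifier of Gevrey class $\beta$ supported in $[-\frac14,\frac14]$.

Choose circle diffeomorphisms $\gamma_g,\gamma_h$ representing $g,h$ on $[-4,4]$, as in Section 2. Define an odd diffeomorphism $\Psi:\mathbb R/2N\mathbb Z\to S^1$ by

$$\Psi(y)=\psi(y)^+\quad(1\le y\le N-1),$$

$$\Psi(y)=\gamma_g\kappa_0(y),\qquad\Psi(N+y)=\gamma_h\kappa_\pi(y)\qquad(|y|\le3).$$

These definitions agree on the overlaps.

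**Step 2: interior energies.** Call $k$ *interior* if $3\le|k|\le N-3$. Up to affine maps, the interior embeddings belong to a fixed finite list, because each is determined by three consecutive ratios of slopes and the sign of $k$. Lemma 6 therefore bounds the tails of all interior $A_k$ in the state $\omega$, with uniform constants.

Let $Q_{\rm e}$ and $Q_{\rm o}$ be the products of the projections $1_{[0,E]}(A_k)$ over even and odd interior $k$. For $E=C\log^\beta(N/\eta)$ we get

$$\|(1-Q_{\rm e}Q_{\rm o})\Xi\|\le\eta/2 .$$

**Step 3: low rank.** Put

$$\Gamma=\operatorname{Ad}U(\gamma_g)(\Gamma_0)\,\operatorname{Ad}U(\gamma_h)(\Gamma_\pi).$$

This is the product of the non-interior $Y_k$, followed by the non-interior $X_k$. It commutes with the even interior $A_k$, by locality. Hence

$$\Gamma Q_{\rm e}Q_{\rm o}=\Big(Q_{\rm e}\prod_{\text{interior}}Y_k^{-1}\Big)\,Z\,\Big(Q_{\rm o}\prod_{\text{interior}}X_k^{-1}\Big).$$

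The brackets have norms at most $e^{bNE}$ and $e^{aNE}$. By (3), this operator is within $\eta/2$ of one of rank at most $d(CN^2E)$.

**Step 4: transfer to $M$.** Conjugate $\pi_+$ by $\operatorname{Ad}U(\gamma_g)$ and $\pi_-$ by $\operatorname{Ad}U(\gamma_h)$. This gives isomorphisms $\pi_+^g:B(\mathcal H)\to(gF)'$ and $\pi_-^h:B(\mathcal H)\to hF$, which fix $\mathcal R(g(1))$ and $\mathcal L(h(-1))$ respectively.

Since $\pi_-^h$ fixes $gF$, the composite $\Theta=\pi_-^h\pi_+^g$ is an isomorphism of $B(\mathcal H)$ onto $M$. It fixes $Q_{\rm e}$ and $Q_{\rm o}$.

The map $\pi_+^g$ sends the first factor of $\Gamma$ to $\alpha_g(T_+)$, which $\pi_-^h$ fixes. It fixes the second factor, which $\pi_-^h$ sends to $\alpha_h(T_-)$. Thus $\alpha_g(T_+)\alpha_h(T_-)Q_{\rm e}Q_{\rm o}$ is within $\eta/2$ of an element of $M$ of rank at most $d(CN^2E)$.

Apply this to $\Xi$ and use Step 2. The remaining factors $\alpha_g(T_-)$ and $\alpha_h(T_+)$ are contractions that commute with $M$. ∎

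### Repeating the test

**Proposition 8.** For $0<\eta<\frac12$ there is a cut $F^\eta$ in $(-r,r)$ with the following property. Let $g,h$ be affine with slopes in $\{1,3\}$ and $h(0)-g(0)=1$. Then $hF^\eta\cap(gF^\eta)'$ contains a projection $p$ with

$$\omega(1-p)\le\eta^2,\qquad\operatorname{rank}p\le\exp\big(C\log^\nu(1/\eta)\big).$$

*Proof.* Put $m=\lceil\log_2(8/\eta)\rceil$. Choose an even integer $\Lambda\ge100$ of size $O(m^2)$ such that

$$11\,(2+m\log4\mu)\sqrt{6/\Lambda}\le\frac1{8\mu}.$$

Put $W=(m+1)\Lambda$. After rescaling and translating, we seek a cut in $(0,W)$, and we have $g(0)=0$ and $h(0)=20W$. For $1\le k\le m$ let

$$F^{(k)}=\tau_{k\Lambda}F,\qquad T_k=\tau_{k\Lambda}(T),\qquad q_k=1-T_k^*T_k .$$

**Step 1: it is unlikely that all tests fail.** Put $\bar q_k=\mathsf E(q_k)$ and $p_k=\omega(\bar q_1\cdots\bar q_k)$, with $p_0=1$. We claim that $p_m\le(4\mu)^{-m}$.

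Suppose not. Then $p_{k-1}>(4\mu)^{-m}$ for all $k\le m$. So the state $\omega(\bar q_1\cdots\bar q_{k-1}\,\cdot\,)/p_{k-1}$ on $\mathcal C(k\Lambda-\frac\Lambda2,k\Lambda+\frac\Lambda2)$ is dominated by $(4\mu)^m\omega$. Lemma 4 and (4) give $p_k/p_{k-1}\le1/(4\mu)$ for every $k$, a contradiction.

Applying (1) in each of the $m$ commuting algebras gives

$$\omega(q_1\cdots q_m)\le\mu^mp_m\le4^{-m}.\tag{5}$$

**Step 2: cut at the first success.** Put

$$S_k=T_k(q_1\cdots q_{k-1})^{1/2}\quad(1\le k\le m),\qquad S_0=(q_1\cdots q_m)^{1/2}.$$

Then $\sum_{k=0}^mS_k^*S_k=1$. By Lemma 3, choose unitaries $u_k\in\mathcal B(0,W)$ with $u_kF^{(k)}u_k^*=F^{(1)}$, and put $u_0=1$. Choose isometries $\iota_0,\dots,\iota_m\in\mathcal B(0,1)\subset F^{(1)}$ with orthogonal ranges. Then

$$v=\sum_{k=0}^m\iota_ku_kS_k\in\mathcal B(0,W)$$

is an isometry.

Put $M_{kl}=hF^{(l)}\cap(gF^{(k)})'$, and expand $\alpha_g(v)\alpha_h(v)\Xi$ as a sum over $k$ and $l$. By (5), the terms with $k=0$ or $l=0$ sum to a vector of norm at most $2\cdot2^{-m}\le\eta/4$.

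For $k,l\ge1$, apply Lemma 7 to $\alpha_g(T_k)\alpha_h(T_l)\Xi$ with accuracy $\eta/(4m^2)$. Here $\Delta=O(m^3)$, so the approximating vector has $M_{kl}$-rank at most $d(n)$ with $n=Cm^\beta\log^2m$. The other factors are contractions that do not increase this rank:

- $\alpha_g(q_j)$ commutes with $M_{kl}$ for $j<k$, and $\alpha_h(q_j)\in M_{kl}$ for $j<l$;
- $\alpha_g(u_k)\alpha_h(u_l)$ conjugates $M_{kl}$ onto $M_{11}$;
- $\alpha_g(\iota_k)$ commutes with $M_{11}$, and $\alpha_h(\iota_l)\in M_{11}$.

Hence $\alpha_g(v)\alpha_h(v)\Xi$ is within $\eta/2$ of a vector of $M_{11}$-rank at most $m^2d(n)$.

**Step 3: replace $v$ by a unitary.** Take a nonzero projection $e\in\mathcal B(0,W)$ with $\|e\Xi\|\le\eta/8$. In a type III factor, $v(1-e)$ extends to a unitary $\tilde v$, and $\|(\tilde v-v)\Xi\|\le\eta/4$. So $\alpha_g(\tilde v)\alpha_h(\tilde v)\Xi$ is within $\eta$ of a vector of $M_{11}$-rank at most $m^2d(n)$.

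Put $F^\eta=\tilde v^*F^{(1)}\tilde v$. This cut does not depend on $g,h$. For the factor $hF^\eta\cap(gF^\eta)'$, the vector $\Xi$ is within $\eta$ of a vector of rank at most $m^2d(n)$. Let $p$ be the support of that vector in this factor. By (C),

$$\log\operatorname{rank}p\le Cm^{\beta/2}\log m\le Cm^\nu .\qquad∎$$

## 6. Proof of Theorem 1

Throughout this section, $\eta$ is sufficiently small.

### 6.1 The exact scaling equation

Put $F_j=\tau_{j+1/2}F^\eta$ and $M_j=F_j\cap F_{j-1}'$. Since $M_i\vee\dots\vee M_j=F_j\cap F_{i-1}'$, this is a cell decomposition.

Both $F_1$ and $\delta F_0$ are cuts in $(\frac32-3r,\frac32+3r)$. Lemma 3 gives a unitary $u$ in the algebra of this interval, and hence in $M_1\vee M_2$, with $uF_1u^*=\delta F_0$. Let $\mathbf u=\prod_j\tau_{3j}(u)$. Conjugation by this formal product is well defined on local observables, and

$$\mathbf u^*\delta(M_0)\mathbf u=F_1\cap F_{-2}'=M_{-1}\vee M_0\vee M_1 .$$

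Isomorphisms of type I factors are spatial, and $\delta\tau_1=\tau_3\delta$. So there is a single unitary $w:\mathcal K\to\mathcal K^{\otimes3}$ with

$$\delta(x)=\mathbf u\,(wxw^*)_{3j-1,\,3j,\,3j+1}\,\mathbf u^*\qquad(x\in M_j).\tag{6}$$

This is a scale-changing version of the two-layer form of a quantum cellular automaton [23]. We call $(u,w)$ the *exact layer*. It acts on states by $\phi\mapsto\phi\circ\delta^{-1}$, so it fixes $\omega$.

Run the exact layer on $\omega$. Before it, between its two stages, and after it, each one-site marginal is unitarily equivalent to the restriction of $\omega$ to one of

$$F_0\cap F_{-1}',\qquad\delta F_0\cap F_0',\qquad F_2\cap(\delta F_0)'.$$

By translation covariance there are at most three distinct marginals. Proposition 8 gives a finite-rank projection $p$ on $\mathcal K$ that carries weight at least $1-\eta^2$ in each of them. Choose a unit vector $|*\rangle\perp p\mathcal K$, and put

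$$V=p\mathcal K\oplus\mathbb C|*\rangle,\qquad D=\dim V\le\exp\big(C\log^\nu(1/\eta)\big).$$

### 6.2 Truncated gates

Let $\rho_1,\rho_2$ be the density matrices of $\omega$ on one site and on two adjacent sites. Let $\Pi_i$ be the spectral projection of $\rho_i$ for $[\eta^2/D^2,1]$. The eigenvalues beyond the largest $D^2$ sum to at most $2\eta^2$. Therefore

$$\operatorname{Tr}\rho_i(1-\Pi_i)\le3\eta^2,\qquad\Pi_i\le(D/\eta)^2\rho_i .\tag{7}$$

Define contractions $\tilde w:V\to V^{\otimes3}$ and $\tilde u:V^{\otimes2}\to V^{\otimes2}$ by

$$\tilde w=p^{\otimes3}\,w\,\Pi_1\,p,\qquad\tilde u=p^{\otimes2}\,\Pi_2\,u\,p^{\otimes2}.$$

Call the three projections in each product *checks*. With $\varpi=1_V/D$, define channels

$$\mathcal W(\rho)=\tilde w\rho\tilde w^*+\operatorname{Tr}[(1-\tilde w^*\tilde w)\rho]\,\varpi^{\otimes3},\qquad\mathcal U(\rho)=\tilde u\rho\tilde u^*+\operatorname{Tr}[(1-\tilde u^*\tilde u)\rho]\,\varpi^{\otimes2}.$$

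On the second branch we say that the gate *errs*. A gate errs with certainty if one of its inputs is $|*\rangle$. We call $(\mathcal U,\mathcal W)$ the *noisy layer*. It will be made isometric in Section 6.5.

Consider a finite circuit of these gates with $n$ checks. Compare it with the exact circuit on the same input, which is supported on the spaces $V$.

**(G1)** Suppose that each check, inserted alone in the exact circuit, would fail with probability at most $f$. Then the outputs differ by at most $4n\sqrt f$, and some gate errs with probability at most $2n\sqrt f$.

**(G2)** Suppose that the probability that some gate errs is $q<1/n$. Then the outputs differ by at most $4\sqrt{nq}$. Moreover, the exact state at each check is within $4\sqrt{nq}$ of a state that passes that check with certainty.

To prove these, purify the input. Let $\xi$ be the exact output vector and $\xi'$ the output with all checks inserted, so that $q=1-\|\xi'\|^2\le2\|\xi-\xi'\|$. The output states differ by at most $2\|\xi-\xi'\|+q$. Telescoping in one order gives $\|\xi-\xi'\|\le n\sqrt f$. Telescoping in the other order gives $n$ terms whose squared norms sum to $q$, so $\|\xi-\xi'\|\le\sqrt{nq}$. Applying this to initial segments of the circuit gives the last assertion.

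A pair $(j,j+1)$ with $j\in\{3i,3i+1,3i+2\}$ depends only on the parent pair $(i,i+1)$, through two gates $\mathcal W$ and one gate $\mathcal U$. Call the resulting channels on $V\otimes V$, in this order, $\Phi_L,\Phi_C,\Phi_R$. Let $\Phi_0$ be the channel from site $i$ to site $3i$.

Let $\hat\rho$ be the normalized compression of $\rho_2$ to $V\otimes V$. Then $\|\hat\rho-\rho_2\|_1\le C\eta$. In the exact layer on $\omega$, every check fails with probability at most $3\eta^2$. So (G1) gives

$$\|\Phi(\hat\rho)-\hat\rho\|_1\le C\eta^{1/2}\qquad(\Phi=\Phi_L,\Phi_C,\Phi_R).\tag{8}$$

### 6.3 The noisy layer returns to the vacuum

An approximate fixed point need not be close to an exact one. We exclude spurious fixed points by proving a Doeblin condition. Mixing is also the mechanism behind the noise resilience of MERA in [22]. Fix $\theta=10^{-3}$.

**Lemma 9.** There are $c>0$ and an integer $t=O(\log\log(1/\eta))$ with the following property. For any composition of $t$ channels from $\{\Phi_L,\Phi_C,\Phi_R\}$ and any input, at least one of the following holds:

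- the probability that some gate errs is at least $c/t$;
- the output is within $\theta$ of $\rho_2$.

The same holds for $\Phi_0^t$, with $\rho_1$ in place of $\rho_2$.

*Proof.* There are at most $9t$ checks. Choose $c$ so that, when the first alternative fails, both bounds in (G2) are at most $\theta/3$.

Let $(i,i+1)$ be the input pair and $(j,j+1)$ the output pair. By (6), the exact output is the input state evaluated on

$$\delta^{-t}(M_j\vee M_{j+1})\subset\mathcal B(x-2\cdot3^{-t},\,x+2\cdot3^{-t}),\qquad x=3^{-t}(j+\tfrac12)\in[i,i+1].$$

If $x$ is within $\frac14$ of $i$ or $i+1$, then $\mathcal B(x-\frac18,x+\frac18)$ lies in one input cell, which is checked by $\Pi_1$. Otherwise $\mathcal B(3x-\frac18,3x+\frac18)\subset M_{3i+1}\vee M_{3i+2}$, which is checked by $\Pi_2$ in the first layer.

In both cases, (G2) and (7) show that the exact state on this interval is within $\theta/3$ of a state dominated by $(D/\eta)^2\omega$. The exact output sees only a concentric subinterval of relative length at most $48\cdot3^{-t}$. Apply Lemma 5 with accuracy $\theta/3$. Since $\log(D/\eta)=O(\log(1/\eta))$, a value $t=O(\log\log(1/\eta))$ suffices.

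For $\Phi_0^t$, use the first case with $x=i$. ∎

**Lemma 10.** There is $\kappa\ge D^{-Ct}$ with the following property. For any composition $\Phi$ of $2t$ channels from $\{\Phi_L,\Phi_C,\Phi_R\}$ and any state $\rho$, we have $\Phi(\rho)\ge\kappa\sigma$ for some state $\sigma$ within $\frac12$ of $\hat\rho$.

*Proof.* Say that a state $\sigma$ is *reached* if, after some number $k\le2t$ of the steps, the evolved state dominates $D^{-Ct}\sigma$. The constant $C$ increases finitely many times below. By (8), it suffices to reach a state within $\frac14$ of $\hat\rho$. Since $\varpi\otimes\varpi\ge D^{-2}\hat\rho$, it also suffices to reach $\varpi\otimes\varpi$.

By Lemma 9, we may assume that one specific gate in the first $t$ steps errs with probability at least $c/(3t^2)$. If it is a gate $\mathcal W$, it feeds $\varpi\ge D^{-1}|*\rangle\langle*|$ into the gate $\mathcal U$ of the same step. So in every case some gate $\mathcal U$ errs with probability at least $c/(3t^2D)$.

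At least one output of this gate belongs to the retained pair. We therefore reach $\sigma\otimes\varpi$ or $\varpi\otimes\sigma$, for some state $\sigma$, within $t$ steps. The two cases are mirror images, and we treat the first.

On the input $\sigma\otimes\varpi$, with weight at least $D^{-2}$, the right gate $\mathcal W$ and then $\mathcal U$ both receive $|*\rangle$ and err. Hence

$$\Phi_L(\sigma\otimes\varpi)\ge D^{-2}\,\Phi_0(\sigma)\otimes\varpi,\qquad\Phi_C(\sigma\otimes\varpi),\ \Phi_R(\sigma\otimes\varpi)\ge D^{-2}\,\varpi\otimes\varpi .$$

We are done unless the next $t$ steps are all of type $L$. In that case we reach $\Phi_0^k(\sigma)\otimes\varpi$ for every $k\le t$.

Apply Lemma 9 to $\Phi_0^t$. In the first alternative, $\Phi_0^k(\sigma)\ge(c/t^2)\varpi$ for some $k\le t$, and we are done.

In the second, $\sigma_1=\Phi_0^t(\sigma)$ is within $2\theta$ of the left marginal of $\hat\rho$. By Uhlmann's theorem, $\sigma_1$ has an extension $\sigma_2$ to $V\otimes V$ with $\|\sigma_2-\hat\rho\|_1\le2\sqrt{2\theta}<\frac14$. Averaging $\sigma_2$ over the $D^2$ Weyl unitaries of the right site gives $\sigma_1\otimes\varpi$. Thus $\sigma_1\otimes\varpi\ge D^{-2}\sigma_2$, and $\sigma_2$ is reached. ∎

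### 6.4 Invariant states

By Lemma 10, the images of any two states under $2t$ steps are at distance at most $2(1-\kappa)+\kappa$. So these compositions contract traceless Hermitian operators by the factor $1-\kappa/2$ in trace norm.

Let $\phi$ be any state of the $V$-chain that is fixed by the noisy layer. Let $\varepsilon_1$ be the supremum, over adjacent pairs, of the distance from its marginal to $\hat\rho$. Each such marginal is the image of another one under $2t$ steps. By (8),

$$\varepsilon_1\le(1-\kappa/2)\varepsilon_1+Ct\eta^{1/2},\qquad\text{so}\qquad\varepsilon_1\le Ct\,D^{Ct}\eta^{1/2}\le\eta^{1/4}.\tag{9}$$

The last inequality holds because $\nu<1$ gives $t\log D=o(\log(1/\eta))$.

Regard $\phi$ as a state of the CFT. Each check depends on at most two adjacent input sites. By (9), in the exact layer on $\phi$ it fails with probability at most $C\eta^{1/4}$. A set $X$ of output sites depends on $O(|X|)$ gates. So (G1) and the invariance of $\phi$ give

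$$|\phi(x)-\phi(\delta^{-1}x)|\le C|X|\,\eta^{1/8}\|x\|\qquad(x\in M_X).$$

For $k\ge1$, each $\delta^{-k}(M_j)$ lies in the algebra of two adjacent cells. So $\delta^{-k}(M_X)$ involves at most $2|X|$ cells. For some $k=O(\log(2+\operatorname{diam}X))$ it lies in a single adjacent pair, where (9) applies. Telescoping and using $\omega\circ\delta=\omega$, we obtain

$$\|(\phi-\omega)|_{M_X}\|\le C\eta^{1/8}\,|X|\log(2+\operatorname{diam}X).\tag{10}$$

### 6.5 Making the layer isometric

Let $G=\mathbb C|0\rangle\oplus V^{\otimes4}$. Both $\mathcal W$ and $\mathcal U$ have Stinespring isometries with environment $G$, in which the environment is $|0\rangle$ exactly on the branch without error. For $\mathcal W$, take

$$\xi\mapsto\tilde w\xi\otimes|0\rangle+D^{-3/2}\sum_ee\otimes\big(e\otimes(1-\tilde w^*\tilde w)^{1/2}\xi\big),$$

where $e$ runs over an orthonormal basis of $V^{\otimes3}$. The formula for $\mathcal U$ is analogous.

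Put $\hat V=V\otimes G$, so that $\chi=D(1+D^4)$. Embed $\hat V$ in $\mathcal K$ so that $\xi\otimes|0\rangle\mapsto\xi$. Call the factor $G$ at a site its *register*. Define the MERA as follows.

- At site $j$, the isometry $\hat w$ applies the dilation of $\mathcal W$ and stores the environment in register $3j$. It moves the old register to $3j+1$, and prepares register $3j-1$ in $|0\rangle$.
- On $(3j+1,3j+2)$, the unitary $\hat u$ extends the dilation of $\mathcal U$, using the blank register $3j+2$ as environment. It acts trivially on register $3j+1$.

On the factors $V$, this MERA acts as the noisy layer. So if $\hat\omega$ is scale-invariant, its marginal $\phi$ on these factors satisfies (10).

A register at a site not congruent to $1$ modulo $3$ records one gate. By (G1), it differs from $|0\rangle$ with probability at most $C\eta^{1/8}$. By invariance, register $3j+1$ has the same state as register $j$. Since $|j|<|3j+1|$, induction extends the bound to all registers.

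Hence on $X$ the state $\hat\omega$ is within $C|X|\eta^{1/16}$ of $\phi$ tensored with blank registers. Combine this with (10) and take $\eta=c\varepsilon^{16}$. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

Let $p\in M_0$ be the projection onto the given subspace, so that $\omega(1-p)\le\varepsilon$. Note that $\mathcal B(0,\frac14)\subset M_0\subset\mathcal B(-1,1)$. Identify $\mathcal A_{\mathbb R}(I)$ with the first tensor factor of $\mathcal C(I)$, and let $P\ge0$ be its translation generator.

**Low-energy excitations are almost supported in $p$.** Put

$$y=(\mathrm{id}\otimes\omega)\,\mathsf E(1-p)\in\mathcal A_{\mathbb R}(-1,1).$$

For a unitary $v\in\mathcal A_{\mathbb R}(0,\frac14)$ we have $\omega(v^*(1-p)v)=\|y^{1/2}v\Omega\|^2$.

The function $z\mapsto y^{1/2}e^{izP}v\Omega$ is holomorphic and bounded by $1$ in the upper half-plane. By locality, its norm is at most $\sqrt\varepsilon$ for real $|z|\ge2$. For $0<\zeta\le1$, these two half-lines have harmonic measure at least $\zeta/4$ at $i\zeta$. The two-constants theorem and the bound $\|(1-e^{-\zeta P})v\Omega\|\le\zeta\|Pv\Omega\|$ give

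$$\omega(v^*(1-p)v)^{1/2}\le\varepsilon^{\zeta/8}+\zeta\|Pv\Omega\|.\tag{11}$$

**Encoding $k$ bits with energy $O(k^2)$.** The unitaries that are smooth under translations generate $\mathcal A_{\mathbb R}(0,1)$, and $\omega$ is not a trace on this type III factor. So there are a unitary $v_0$ with $[P,v_0]$ bounded and an operator $0\le b_0\le1$, both in $\mathcal A_{\mathbb R}(0,1)$, with $\omega(v_0^*b_0v_0)\ne\omega(b_0)$. Replacing $b_0$ by an affine function of itself, we may assume that for some $\theta>0$,

$$\omega(b_0)=\tfrac12-2\theta,\qquad\omega(v_0^*b_0v_0)=\tfrac12+2\theta .$$

Divide $(0,\frac14)$ into $k$ equal intervals, and let $v_j,b_j$ be the affine copies of $v_0,b_0$ in them. For $S\subset\{1,\dots,k\}$ put $v_S=\prod_{j\in S}v_j$. Then $\|Pv_S\Omega\|\le Ck^2$. By locality, measuring $b_j$ in the state $\omega(v_S^*\cdot v_S)$ decides whether $j\in S$ with success probability $\frac12+2\theta$.

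Take $\zeta=c_1/k^2$ and $k=\lfloor c_2\log^{1/2}(1/\varepsilon)\rfloor$, choosing first $c_1$ and then $c_2$ small. By (11), each of these $2^k$ states on $M_0$ is within $\theta$ of a state supported in $p$.

We have encoded $k$ bits in dimension $\chi$ so that any chosen bit can be recovered with probability at least $\frac12+\theta$. Nayak's bound for quantum random access codes [20] gives

$$\lceil\log_2\chi\rceil\ge\big(1-h_2(\tfrac12+\theta)\big)\,k,$$

where $h_2$ is the binary entropy. This proves Theorem 2. ∎

## References

1. A. Stottmeister, V. Morinelli, G. Morsella, Y. Tanimoto, *Operator-algebraic renormalization and wavelets*, arXiv:2002.01442.
2. G. Vidal, *Entanglement renormalization*, Phys. Rev. Lett. 99 (2007) 220405.
3. R. Pfeifer, G. Evenbly, G. Vidal, *Entanglement renormalization, scale invariance, and quantum criticality*, Phys. Rev. A 79 (2009) 040301.
4. G. Evenbly, S. White, *Entanglement renormalization and wavelets*, Phys. Rev. Lett. 116 (2016) 140403.
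5. J. Haegeman, B. Swingle, M. Walter, J. Cotler, G. Evenbly, V. Scholz, *Rigorous free-fermion entanglement renormalization from wavelet theory*, Phys. Rev. X 8 (2018) 011003.
6. F. Witteveen, V. Scholz, B. Swingle, M. Walter, *Quantum circuit approximations and entanglement renormalization for the Dirac field in 1+1 dimensions*, arXiv:1905.08821.
7. F. Witteveen, M. Walter, SciPost Phys. 10 (2021) 143.
8. R. König, V. Scholz, *Matrix product approximations to conformal field theories*, arXiv:1509.07414.
9. G. Cheng, L. Chen, Z.-C. Gu, L.-Y. Hung, Phys. Rev. X 15 (2025) 011073.
10. C. Jones, N. Sopenko, R. Thorngren, *Quantum cellular automata and invertible phases of matter*, arXiv:2608.26456.
11. Y. Kawahigashi, R. Longo, M. Müger, *Multi-interval subfactors and modularity of representations in conformal field theory*, Commun. Math. Phys. 219 (2001) 631.
12. R. Longo, K.-H. Rehren, *Local fields in boundary conformal QFT*, arXiv:math-ph/0405067; *How to remove the boundary in CFT*, arXiv:0712.2140, Section 3.
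13. V. Morinelli, Y. Tanimoto, M. Weiner, *Conformal covariance and the split property*, arXiv:1609.02196.
14. D. Buchholz, C. D'Antoni, R. Longo, *Nuclearity and thermal states in conformal field theory*, Commun. Math. Phys. 270 (2007) 267.
15. K. Fredenhagen, M. Jörß, *Conformal Haag–Kastler nets, pointlike localized fields and the existence of operator product expansions*, Commun. Math. Phys. 176 (1996) 541.
16. R. Goodman, N. Wallach, *Projective unitary positive-energy representations of Diff(S¹)*, J. Funct. Anal. 63 (1985) 299.
17. M. Pimsner, S. Popa, *Entropy and index for subfactors*, Ann. Sci. École Norm. Sup. 19 (1986) 57; for infinite factors, R. Longo, Commun. Math. Phys. 126 (1989) 217.
18. Y. Zhu, *Modular invariance of characters of vertex operator algebras*, J. Amer. Math. Soc. 9 (1996) 237.
19. OpenAI, *Strongly rational unitary vertex operator algebras and conformal nets*, preprint, September 2026, github.com/openai/math.
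20. A. Nayak, *Optimal lower bounds for quantum automata and random access codes*, FOCS 1999.
21. Y. Kawahigashi, R. Longo, *Classification of local conformal nets. Case c < 1*, Ann. of Math. 160 (2004) 493; F. Xu, *Jones–Wassermann subfactors for disconnected intervals*, Commun. Contemp. Math. 2 (2000) 307.
22. I. Kim, B. Swingle, *Robust entanglement renormalization on a noisy quantum computer*, arXiv:1711.07500.
23. B. Schumacher, R. Werner, *Reversible quantum cellular automata*, arXiv:quant-ph/0405174.
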